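\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
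\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Exceptional zeros in arbitrary rank]{On exceptional zeros for elliptic curves of arbitrary rank over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the exceptional zero theorem for modular elliptic curves over totally real fields to curves of any rank. The $p$-adic $L$-function vanishes to order at least the number of exceptional places plus the corank of the Selmer group. The corresponding Taylor coefficient is the extended $p$-adic regulator times a constant, which we express by complex $L$-values twisted by characters of conductor prime to $p$. Apart from ordinarity nothing is assumed about $p$, the field or the Galois representation. If $p$ is odd and the residual representation is irreducible, the constant is divisible by the factors predicted by the conjecture of Birch and Swinnerton-Dyer. The method is to create further exceptional zeros at auxiliary primes and to use them to carry the bounds given by CM points over to the cyclotomic direction.
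\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a totally real field $F$, a modular elliptic curve $E/F$ and a prime $p$. Suppose that at each place above $p$ the reduction of $E$ is multiplicative or good ordinary. Write $S_1$ for the set of these places where it is split multiplicative, $S_2$ for the set of the others, and $r=\sharp S_1$. Let $L_p(E,s)$ be the cyclotomic $p$-adic $L$-function, divided by a period $\Omega$ (section \ref{ss:L}). The main theorem of Spie{\ss} \cite{Sp} consists of the two assertions
\begin{align}
&\ord_{s=0}L_p(E,s)\ \ge\ r,\label{old1}\\
&L_p^{(r)}(E,0)\ =\ r!\prod_{\fp\in S_1}\cL_\fp(E)\prod_{\fp\in S_2}e_\fp(1)\cdot\frac{L(E,1)}{\Omega}.\label{old2}
\end{align}
Here $e_\fp(1)\neq0$ is an Euler factor, $q_\fp$ is the Tate period and $\cL_\fp(E)=\log_p(N_{F_\fp/\Q_p}q_\fp)/\ord_\fp(q_\fp)$. Formula \eqref{old2} goes back to Greenberg and Stevens \cite{GS} for $F=\Q$ and to Mok \cite{Mo} for $r=1$. In \cite{Sp} it is subject to restrictions on $p$ and $E$, which have since been removed \cite{BDJ,GR}.

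These statements take no account of rational points. The conjecture of Mazur, Tate and Teitelbaum \cite{MTT} (see \cite{Di} for number fields) predicts that the order of vanishing is $r+\mathrm{rank}\,E(F)$. Let $\rho\ge\mathrm{rank}\,E(F)$ be the corank of the $p^\infty$-Selmer group of $E/F$. We prove, without any further hypothesis, that
\begin{align}
&\ord_{s=0}L_p(E,s)\ \ge\ r+\rho,\label{new1}\\
&L_p^{(r+\rho)}(E,0)\ =\ (r+\rho)!\ \cR_p(E)\prod_{\fp\in S_2}e_\fp(1)\cdot c(E)\label{new2}
\end{align}
(Theorem \ref{thm:main}). The extended regulator $\cR_p(E)$ is defined in section \ref{ss:heights}; for $\rho=0$ it is $\prod\cL_\fp(E)$. The constant $c(E)$ is $L(E,1)/\Omega$ if $\rho=0$, so \eqref{old2} is a special case. In general it is given by
\begin{equation}\label{new3}
\lim_n\ \sum_g\Theta_{Q_n}(g)\,\lambda_n(g)^\rho\ =\ \rho!\ \cR_\lambda(E)\prod_{v\in Q}(a_v-2)\cdot c(E).
\end{equation}
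Here $\lambda$ is any \emph{tame direction}, that is, a suitable sequence of characters $\lambda_n:G_F\to\Z/p^n$ ramified only at sets $Q_n$ of good primes not above $p$. The $\Theta_{Q_n}(g)$ are the modular symbols of modulus $Q_n$, the $a_v$ are limits of traces of Frobenius, and $\cR_\lambda(E)$ is the regulator of the height pairing attached to $\lambda$. We show that $\lambda$ can always be chosen with $\cR_\lambda(E)\ne0$. Thus \eqref{new2} is an exact formula. If $p$ is odd and $E[p]$ is irreducible we show moreover that
\begin{equation}\label{new4}
c(E)\ \in\ \sharp\bigl(\Sha(E/F)[p^\infty]/\mathrm{div}\bigr)\cdot\prod_vc_v\cdot\Z_p,
\end{equation}
where $\mathrm{div}$ is the maximal divisible subgroup and the $c_v$ are the Tamagawa numbers. We do not prove that $\cR_p(E)$ or $c(E)$ is non-zero, nor that $c(E)$ has the conjectured value.

For $F=\Q$ the bound \eqref{new1} is a theorem of Kato \cite{Ka}. Formulas of type \eqref{new3} were conjectured by Mazur and Tate \cite{MT} and have been studied over $\Q$ by means of Kato's Euler system \cite{BKS,BH}. For real quadratic $F$, Loeffler and Zerbes \cite{LZ} prove Kato's divisibility when $p$ is split and of good ordinary reduction (so $r=0$), under a large image hypothesis. The Eisenstein congruences of Wan \cite{Wan} bound Selmer groups in the opposite direction. For a general $F$ no analogue of Kato's classes is known.

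We now describe the proof. Limits of characters ramified at a bounded number of varying primes form families over power series rings (chapter \ref{s:fam}). A family has a $p$-adic L-function $\theta$ and an algebraic counterpart $\delta$, the determinant of a Selmer complex. We prove that $\delta$ divides $\theta$ for families containing both the cyclotomic and tame directions. Comparing Taylor coefficients then gives \eqref{new1}--\eqref{new4} (chapter \ref{s:main}).

The main tool is developed in chapter \ref{s:aux}. Given a prime factor $\varpi$ of $\delta$, we add variables $t_i$ ramified at primes whose Euler factor vanishes on a divisor $u=0$. In the simplest case the factor $u\varpi$ is then deformed into an irreducible factor of the shape $u\varpi+t$. In this way an arbitrary zero of $\delta$ is joined to an exceptional zero, whose position we can choose.

In chapter \ref{s:ac} CM points show that the zeros of $\delta$ are zeros of $\theta$ for anticyclotomic families over a CM field. After base change this concerns a product of twists by characters $\chi$ of the totally real subfield. Different twists have different exceptional zeros, and so the product can be taken apart. In chapter \ref{s:real} we let $\chi$ vary. The exceptional zeros ensure that the relevant components of $\delta=0$ meet the anticyclotomic slice through every $\chi$, and the divisibility spreads from these slices to the whole family.

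Several ingredients come from earlier work. Patching of Galois cohomology along an ultrafilter is used by Sweeting \cite{Sw}, and $p$-adic $L$-functions in tame variables by Kriz and Nordentoft \cite{KN}. Section \ref{ss:ES} adapts the method of Bertolini and Darmon \cite{BD}, as extended by Longo \cite{Lo} and Nekov\'a\v r \cite{N2}. The idea of approaching the cyclotomic variable by base change of anticyclotomic results appears in work of Van Order \cite{VO}. The choice of auxiliary primes by the values of cocycles is Kolyvagin's.

\medskip
\paragraph{\it Notation}
We fix an isomorphism $\mathbb C\cong\overline\Q_p$, a basis of $\Z_p(1)$ and a non-principal ultrafilter on $\N$. Limits and the words ``almost all $n$'' refer to the ultrafilter, so every sequence in a compact space converges. Galois characters are identified with idele class characters. We put $T=T_pE$ and $V=T\otimes\Q_p$, with Weil pairing $\langle\,,\rangle$. For $\fp\mid p$ let $0\to T^+\to T\to T^-\to0$ be the ordinary filtration and $\alpha_\fp\in\Z_p^*$ the eigenvalue of Frobenius on the unramified quotient $T^-$. A prime is \emph{good} or \emph{bad} according to the reduction of $E$.

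The letter $k$ denotes a totally real or CM field, obtained from $F$ by a tower of cyclic extensions, over which $V$ is absolutely irreducible. The last condition is automatic for totally real $k$. By cyclic base change $E/k$ corresponds to a cuspidal representation $\pi_k$. If $k$ is CM, then $k^+$ is its totally real subfield and $g^c$ is the conjugate of $g\in G_k$ by a fixed $c\in G_{k^+}-G_k$.

\section{Generalities on families of characters}\label{s:fam}

\subsection{Families}\label{ss:fam}

\begin{definition}
A family $\kappa$ over $k$ consists of a free $\Z_p$-module $\Gamma$ of finite rank, continuous homomorphisms $\kappa_n:G_k\to\Gamma/p^n$ and a finite set $Q$ of sequences $v=(v_n)$ of primes of $k$. For almost all $n$ we require that the $v_n$ are distinct with $Nv_n\equiv1\bmod p^n$, and that $\kappa_n$ is trivial at infinity and unramified outside $p$ and $Q_n=\{v_n\mid v\in Q\}$.
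\end{definition}

The group $\bG=G_k^\N$ acts on $T$ by passage to the limit, and $\kappa(g)=\lim\kappa_n(g_n)$ is a homomorphism $\bG\to\Gamma$. We embed $G_k$ diagonally. For $v\in Q$ let $\tau_v,\Fr_v\in\bG$ be sequences of generators of tame inertia and of Frobenius elements, and put $a_v=\lim a_{v_n}(E)$. We call $v$ \emph{generic} if no root of $X^2-a_vX+1$ is a root of unity. A $\Z_p^d$-extension gives a family with $Q=\emptyset$; the cyclotomic one is denoted by $\kappa^\cyc$.

Choose a finite set $S$ of primes which contains the bad primes and those above $p$, generates the class group, and is stable under $c$ if $k$ is CM. Let $U_S$ be the group of $S$-units and put
\[
\tilde k=k\bigl(E[p^\infty],U_S^{1/p^\infty}\bigr),\qquad\tilde\bG=G_{\tilde k}^\N,\qquad\bH=G_{\tilde kk^{\rm ab}}^\N .
\]
Inertia groups outside $S$ lie in $G_{\tilde k}$. Suppose that $v\notin S$ splits completely in $k(\mu_{p^n},U_S^{1/p^n})$. Then the power residue symbol $\log_v:\cO_v^*\to\Z/p^n$ kills $U_S$. So it extends to an idele class character $\nu_v$, unramified outside $v$ and trivial at $S$ and at infinity.

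Fix $g_0\in G_k$ whose cyclotomic character is an integer $a\neq1$, and put $m_0=1-a$. By Kummer theory,
\begin{equation}\label{kummer}
g_0\,g\,g_0^{-1}g^{-a}\in G_{\tilde k}\quad\text{for all } g\in G_{k(E[p^\infty])}.
\end{equation}
This element has the same image in $G_k^{\rm ab}$ as $g^{m_0}$.

\begin{definition}
(a) A family is regular if
\begin{itemize}
\item[(i)] for $\fp\mid p$ we have $\kappa(I_\fp)\ne0$, and $\kappa(G_\fp)$ has rank $\ge2$;
\item[(ii)] for $v\in Q$ we have $\kappa(\tau_v)\neq0$, and either $v$ is generic or $\kappa(\tau_v),\kappa(\Fr_v)$ are linearly independent;
\item[(iii)] $\kappa\bigl(G_{k(E[p^\infty])}^\N\bigr)$ has rank $\ge2$.
\end{itemize}
(b) An enlargement of $\kappa$ is a family $\kappa'=(\kappa,\nu)$ with group $\Gamma\oplus\Z_p^m$ and set $Q'\supseteq Q$, such that $\kappa(\Fr_v)\ne0$ and $\nu(\tau_v)\ne0$ for $v\in Q'-Q$.
\end{definition}

Regularity is preserved by enlargement and by restriction to a finite extension of $k$.

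\subsection{$p$-adic $L$-functions}\label{ss:L}

Let $\xi$ be a character of $G_k$ of finite order, with conductor $\mathfrak f=\prod v^{f_v}$, Artin root number $w(\xi)$ and sign $\epsilon$ at the real places. Given periods $\Omega_k^\epsilon\in\mathbb C^*$ put
\[
\Lambda(\xi)=w(\xi)^{-1}(N\mathfrak f)^{1/2}\prod_{\fp\mid p}\alpha_\fp^{-f_\fp}\cdot L(E/k,\xi,1)/\Omega_k^\epsilon .
\]
If $f_v=0$ and $x=\xi(v)$, put
\[
e_v(\xi)=\begin{cases}a_v-x-x^{-1}&v\nmid p\text{ good},\\
(1-x/\alpha_v)(1-1/(x\alpha_v))&v\mid p\text{ good},\\
1-\alpha_v/x&v\mid p\text{ multiplicative}.\end{cases}
\]
Let $\Sigma$ be a finite set of primes, each good or above $p$. Let $\cG_\Sigma$ be the Galois group of the maximal abelian extension of $k$ unramified outside $\Sigma\cup\infty$ and tame outside $p$.

\begin{prop}\label{prop:theta}
The periods can be chosen, independently of $\Sigma$, so that there are $\Theta_\Sigma\in\Z_p[[\cG_\Sigma]]$ with
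$\xi(\Theta_\Sigma)=\Lambda(\xi)\prod_{v\in\Sigma,\,f_v=0}e_v(\xi)$
for all $\xi$ of finite order.
\end{prop}

\begin{proof}
This is the usual construction with modular symbols (cf.\ \cite{MT,Hi,Sp,De}); we recall it because its shape is needed later. Let $\Phi$ be the newform of $\pi_k$. It gives a class in the compactly supported cohomology of the locally symmetric space, in degree equal to the number of infinite places. The $\epsilon$-part of this class spans a one-dimensional Hecke eigenspace with rational eigenvalues. So its periods over all integral Borel--Moore cycles lie in one cyclic subgroup of $\mathbb C$.

Let $\Phi^\dagger$ be obtained from $\Phi$ by applying $1-\alpha_\fp^{-1}\diag(\varpi_\fp^{-1},1)$ at the good $\fp\in\Sigma$ above $p$. For $j\ge1$ put $j_v=j$ if $v\mid p$, and $j_v=1$, $\alpha_v=1$ otherwise. Let $x_j=\prod_{v\in\Sigma}\left(\begin{smallmatrix}\varpi_v^{j_v}&1\\0&1\end{smallmatrix}\right)$. The translate of the diagonal torus by $x_j$ splits into Borel--Moore cycles indexed by the narrow ray class group modulo $\prod v^{j_v}$. The periods of $\prod\alpha_v^{-j_v}\Phi^\dagger$ over them form group ring elements, compatible as $j$ varies. After division by a constant which does not depend on $\Sigma$, their coefficients lie in $\Z_p$. By Hecke's integral their value at $\xi$ is
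\begin{equation}\label{hecke}
L(E/k,\xi,1)\prod_{v\in\Sigma}Z_v(\xi_v),
\end{equation}
up to such a constant and the value of $\xi$ at a fixed idele. Here, for $j$ large,
\[
Z_v(\xi_v)=\frac{[\cO_v^*:1+v^{j_v}]}{\alpha_v^{j_v}L_v(E,\xi,1)}\int_{k_v^*}W_v\bigl(\diag(y,1)x_j\bigr)\xi_v(y)\,d^\times y ,
\]
and $W_v$ is the normalized Whittaker function of $\Phi^\dagger$ for an additive character of conductor $\cO_v$. One finds $Z_v=e_v(\xi)$ if $f_v=0$, and otherwise $\alpha_v^{-f_v}$ times the Gauss sum of $\xi_v$ (see \cite[\S2.6]{Sp} for $v\mid p$). The product of the Gauss sums is $w(\xi)^{-1}(N\mathfrak f)^{1/2}$, up to a constant depending on $\epsilon$ and the value of $\xi$ at a fixed idele. Multiplication by a group element removes the latter.
\end{proof}

We fix such periods and write $\Omega$ for the one belonging to $F$ and the trivial sign. Let $\ell$ be the $\Z_p$-valued idele class character of $F$ which factors through $\kappa^\cyc$ and equals $\log_p\circ N_{F_\fp/\Q_p}$ at $\fp\mid p$. Then $L_p(E,s)$ is the value of $\Theta_{S_1\cup S_2}$ at $\exp(s\ell)$. Up to the period and a factor $\exp(as)$, this is the function of \cite{Sp}.

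Let $\kappa$ be a family. Let $\chi$ be a character of $G_k$ of finite order, tame outside $p$ and unramified at the bad primes not above $p$, with values in the integers $\cO$ of a finite extension of $\Q_p$. Put
\[
A=\cO[[\Gamma]],\qquad R=A[1/p],\qquad A_n=(\cO/p^n)[\Gamma/p^n],
\]
and $\Psi_n=\chi[\kappa_n]:G_k\to A_n^*$, $\Psi=\chi[\kappa]:\bG\to A^*$. The ring $R$ is regular, factorial and Jacobson; $\doteq$ means equality up to a unit of $R$. Let $\Sigma_n$ consist of $Q_n$, the primes above $p$ and the primes where $\chi$ ramifies. We define
\[
\theta(\chi\kappa)=\lim\Psi_n(\Theta_{\Sigma_n})\in A .
\]
If $\kappa$ is regular, then
\begin{equation}\label{dense}
\xi\bigl(\theta(\chi\kappa)\bigr)=\lim\Lambda\bigl(\chi\cdot(\xi\circ\kappa_n)\bigr)
\end{equation}
for all characters $\xi$ of $\Gamma$ of finite order whose restrictions to all $\kappa(I_\fp)$ and $\Z_p\kappa(\tau_v)$ have large order. These $\xi$ are Zariski dense.

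\subsection{Selmer complexes}

We use the Selmer complexes of \cite{N1}. Let $C_n$ be that of $T\otimes A_n(\Psi_n)$ with the following local conditions: the one given by $T^+$ above $p$, no condition at $Q_n$ and infinity, and at every other prime $v$ the unramified condition formed with $(T\otimes\chi)^{I_v}\otimes A_n$. It is a complex of free $A_n$-modules in degrees $\ge0$. Replace it by its minimal model. The rank in each degree is then the dimension of the residual cohomology. This is bounded in $n$, as each prime of $Q_n$ changes it by at most $2$. Hence the differentials converge, and we obtain a complex $C=C(\chi\kappa)$ of finite free $A$-modules. Morphisms and exact triangles pass to the limit in the same way. Let $C^*$ be defined likewise with $\Psi_n^{-1}$ and the strict condition at $Q_n$.

A \emph{point} is a continuous homomorphism $z$ from $A$ to the integers $\cO_z$ of a local field $L_z$. It has characteristic $0$ unless we say otherwise. Characteristic $p$ is allowed only in the situation
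\[
\text{(I)}\qquad k=F,\quad\chi=1,\quad p\text{ is odd and }E[p]\text{ is irreducible,}
\]
where $E[p]$ is absolutely irreducible because it is odd. Put $\Psi_z=z\circ\Psi$, $W=T\otimes L_z(\Psi_z)$, $W^*=T\otimes L_z(\Psi_z^{-1})$ and $C_z=C\otimes_AL_z$. Then
\[
H^i(C_z)=L_z\otimes\varprojlim_j\,\lim_n\,H^i(C_n\otimes\cO_z/\fm_z^j),
\]
and for fixed $j$ the groups on the right have bounded order. So local and global duality and the Euler characteristic formulas carry over to the limit. The error terms, which come from Tamagawa factors and real places, are killed by a fixed power of $p$ \cite[Chapters 6, 7]{N1}. Thus $H^i(C_z)$ is dual to $H^{3-i}(C_z^*)$, and $C_z$ has Euler characteristic $0$. As $W$ and $W^*$ are irreducible, $H^i(C_z)=0$ for $i\ne1,2$. Hence, locally on $\Spec R$, the complex $C$ is given by a square matrix in degrees $1,2$. The determinants define an element
\[
\delta(\chi\kappa)\in R,
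\]
unique up to a unit. It vanishes at $z$ if and only if the spaces $X=H^1(C_z)$ and $X^*=H^1(C_z^*)$, which have equal dimension, are non-zero. In situation (I) the residual cohomology vanishes outside degrees $1,2$. Then $C$ is itself a square matrix over $A$, and we take $\delta\in A$ to be its determinant.

We call $z$ \emph{general} if
\begin{itemize}
\item[(i)] for $\fp\mid p$, the lines $T^-\otimes L_z(\Psi_z^{\pm1})$ have no $G_\fp$-invariants;
\item[(ii)] for $v\in Q$, no non-zero vector of $W$ or $W^*$ is fixed by $\tau_v$ and $\Fr_v$;
\item[(iii)] $\Psi_z^2$ is non-trivial on $\tilde\bG$.
\end{itemize}
In characteristic $p$ we require also that $W$ and $W^*$ have no invariants at the bad primes outside $p$. The local complexes there are then acyclic, so the duality remains valid. For a regular family the points of characteristic $0$ which are not general lie in a closed subset of $\Spec R$ of codimension $\ge2$. This follows condition by condition from regularity, using \eqref{kummer} for (iii).

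At a general point, (i) and (ii) show that $X$ and $X^*$ inject into the limits of the global groups $H^1$. Taking limits of cocycles we obtain
\[
X\hookrightarrow H^1(\bG,W),\qquad X^*\hookrightarrow H^1(\bG,W^*).
\]
Indeed, if $\lim x_n(g_n)=(g-1)w$ for all $g\in\bG$, then for each $j$ the cocycle $x_n$ is the coboundary of $w$ modulo $\fm_z^j$ for almost all $n$.

\begin{lemma}\label{lem:indep}
Let $z$ be general. Let $x_1,\dots,x_a$ and $x_1^*,\dots,x_b^*$ be cocycles representing linearly independent classes in $H^1(\bG,W)$ and $H^1(\bG,W^*)$. Then their values on $\bH$ form a subgroup which spans $W^a\oplus(W^*)^b$.
\end{lemma}

\begin{proof}
An element $g\in\tilde\bG$ with $\Psi_z(g)^2\neq1$ is central in $\bG/\bH$. It acts on $W$ and $W^*$ by distinct scalars different from $1$. So $W\not\cong W^*$, and restriction to $\bH$ is injective on $H^1$. The span is a $\bG$-submodule. If it were proper, a non-zero map to $W$ or $W^*$ would kill it. By Schur's lemma this is a linear relation between the classes.
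\end{proof}

For a family $\kappa'=(\kappa,\nu)$ we write $A'=A[[t_1,\dots,t_m]]$, where $1+t_i$ is the $i$-th basis vector of $\Z_p^m$. For $\phi\in A'[1/p]$ we write $\phi(0)\in R$ for its value at $t=0$.

\begin{lemma}\label{lem:funct}
(a) Let $\kappa'=(\kappa,\nu)$ be a family with $Q'\supseteq Q$. Put $e=\prod_{v\in Q'-Q}\bigl(a_v-\Psi(\Fr_v)-\Psi(\Fr_v)^{-1}\bigr)$. Then
\[
\theta(\chi\kappa')(0)=e\,\theta(\chi\kappa),\qquad\delta(\chi\kappa')(0)\doteq e\,\delta(\chi\kappa).
\]
In situation (I) the unit lies in $A^*$. If $\kappa'$ is an enlargement, or if the new primes are generic, then $e\neq0$.

(b) Let $\kappa$ be regular and let $k'/k$ be cyclic, tame outside $p$ and unramified at the bad primes outside $p$. Then
$\theta_{k'}(\chi\kappa)\doteq\prod_\eta\theta_k(\eta\chi\kappa)$,
where $\eta$ runs over the characters of $\Gal(k'/k)$. Moreover $\delta_k(\chi\kappa)$ divides a power of $\delta_{k'}(\chi\kappa)$.
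\end{lemma}

\begin{proof}
(a) The first formula follows from Proposition \ref{prop:theta}. The cone of $C\to C'\otimes_{A'}A$ is the sum over the new $v$ of the complexes $\Fr_v-1:T\otimes A(\Psi)\to T\otimes A(\Psi)$ in degrees $1,2$. Since $\lim Nv_n=1$, this gives the second.

(b) The $L$-function, the root number and the product of discriminant and conductor are inductive. So $\Lambda(\xi|_{G_{k'}})$ and $\prod_\eta\Lambda(\eta\xi)$ differ by a non-zero factor depending only on the sign of $\xi$. Now use \eqref{dense}. At a point which is general for both fields, restriction is injective on $X$. Such points are dense in every divisor, which gives the last assertion.
\end{proof}

\section{Exceptional zeros at auxiliary primes}\label{s:aux}

In this chapter $\kappa$ is regular, $\chi$ has $p$-power order, and we write $\theta,\delta$ for $\theta(\chi\kappa),\delta(\chi\kappa)$.

\subsection{Computation of an initial form}

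Let $z$ be a general point with $m=\dim X\ge1$. Fix cocycles $x_a$, $x_b^*$ giving bases of $X$, $X^*$. Let $\sigma\in\tilde\bG$ satisfy
\begin{equation}\label{sigma}
\kappa(\sigma)\ne0,\qquad\Psi_z(\sigma)=1,\qquad\text{and, if $k$ is CM,}\quad\kappa(\sigma^c)\neq 0,\quad\Psi_z(\sigma^c)\ne1 .
\end{equation}
Put $u=\Psi(\sigma)-1$.

Suppose given $\sigma_1,\dots,\sigma_m\in\bH\sigma$. Let $M_n/k$ be any finite Galois extension containing $k(E[p^n],U_S^{1/p^n})$ and the fields cut out by $\chi$ and $\kappa_n$, by their conjugates under $c$ if $k$ is CM, and by the $n$-th members of the cocycles. Choose new primes $v_{i,n}$ of degree one, unramified over $\Q$ and with distinct residue characteristics, whose Frobenius in $\Gal(M_n/k)$ is $\sigma_{i,n}$. With $v=v_{i,n}$, put $\nu_{i,n}=\nu_v$ if $k$ is totally real, and $\nu_{i,n}=\nu_v-\nu_v\circ c$ if $k$ is CM. This defines an enlargement $\kappa'=(\kappa,\nu_1,\dots,\nu_m)$, whose new primes are the $v_i$ and, in the CM case, the $v_i^c$. We say that it is \emph{attached to} $(\sigma_i)$, and write $\theta',\delta'$ for its functions. Let $(\mathcal A,\fn)$ be the local ring of $A'$ at $(z,0)$, and $J=(u,t_1,\dots,t_m)\subseteq\fn$.

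\begin{lemma}\label{lem:form}
The $\sigma_i$ can be chosen so that for every attached enlargement $\delta'\in J^{2m}$ and
\[
\delta'\equiv u^m\Delta(t)+(\text{monomials in $u,t$ of degree $>m$ in $t$})\mod\fn J^{2m}.
\]
Here $\Delta$ is a non-zero form of degree $m$, which is squarefree if $z$ has characteristic $0$.
\end{lemma}

\begin{proof}
Put $B_i=\bigl(\langle x_a(\sigma_i),x_b^*(\sigma_i)\rangle\bigr)_{a,b}$ and $\Delta_0=\det(\sum t_iB_i)$. If $\sigma_i=h_i\sigma$ then $x_a(\sigma_i)=x_a(h_i)+x_a(\sigma)$, and similarly for $x_b^*$. If these vectors could be chosen freely, we could achieve $\Delta_0=t_1\cdots t_m$. By Lemma \ref{lem:indep} the possible values include a translate of the $\Z$-span of a basis. In characteristic $0$ this is Zariski dense, so we can make $\Delta_0$ non-zero and squarefree. In characteristic $p\ge3$ we can make the coefficient of $t_1\cdots t_m$ non-zero, because it has degree at most $2$ in the values at each $\sigma_i$.

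At $v_i$, suitable generators $\tau_i$ and $\Fr_i$ act on $\mathcal T=T\otimes A'$ by scalars $1+t_i$ and $1+u_i$, with $u_i\equiv u\bmod(t)$. Since $\lim Nv_{i,n}=1$, the limit of the local cochain complexes is the Koszul complex
\[
\mathcal T\longrightarrow\mathcal T^2\longrightarrow\mathcal T,\qquad w\mapsto(t_iw,u_iw),\quad(w_1,w_2)\mapsto t_iw_2-u_iw_1 .
\]
Here $w_1,w_2$ are the values of a cochain at $\tau_i,\Fr_i$. The local complex at $v_i^c$ is acyclic at $z$, by \eqref{sigma}. With $X'=H^1(C'_{(z,0)})$ we therefore have an exact sequence
\[
0\to X\to X'\xrightarrow{\ x\mapsto(x(\tau_i))\ }W^m\xrightarrow{\ \partial\ }(X^*)^\vee\to H^2(C'_{(z,0)})\to W^m\to0 .
\]
By duality $\partial((w_i))(x^*)=\sum\epsilon_i\langle w_i,x^*(\sigma_i)\rangle$ for some $\epsilon_i\in\Z_p^*$. As $\Delta_0\ne0$, the map $\partial$ is onto. So $\dim X'=2m$, and localization identifies $H^2(C'_{(z,0)})$ with $W^m$.

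The minimal model of $C'$ over $\mathcal A$ is thus a matrix $M$ of size $2m$. Its localization map to the sum of the Koszul complexes is an isomorphism in degree $2$. Hence $M$ is the composite of the localization map in degree $1$ with the Koszul differentials. In particular its entries lie in $J$, and modulo $\fn J$ it is
\[
x\longmapsto\bigl(t_i\,x(\Fr_i)-u_i\,x(\tau_i)\bigr)_i,\qquad x\in X'.
\]
On $X$ this is $(t_ix(\sigma_i))_i$. On a complement of $X$ it is, modulo $(t)$, equal to $-u$ times an isomorphism onto $\ker\partial$. So the part of $\det M$ of lowest degree in $t$ is a non-zero multiple of $u^m\Delta_0(\epsilon_1t_1,\dots,\epsilon_mt_m)$.
\end{proof}

\subsection{Joining a zero to an exceptional zero}

Let $\varpi$ be a prime element of $R$. A \emph{test sequence} for $\varpi$ is an infinite sequence $\sigma^{(j)}\in\tilde\bG$ such that $\chi(\sigma^{(j)})$ is constant, the $\kappa(\sigma^{(j)})$ are non-zero and any four of them are affinely independent. If $k$ is CM we require also that $\kappa(\sigma^{(j)c})\ne0$, that $b=\Psi(\sigma^{(j)}\sigma^{(j)c})$ is independent of $j$, and that $\varpi\nmid b-1$.

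\begin{prop}\label{prop:move}
Suppose that $\delta\ne0$ and $\varpi\mid\delta$. Let a test sequence for $\varpi$ and a non-zero $g\in R$ be given. Then there are a member $\sigma$ of the sequence, a prime factor $u_0\nmid g$ of $\Psi(\sigma)-1$ and elements $\sigma_i\in\bH\sigma$ such that every attached enlargement has the following property. If each prime factor $\phi$ of $\delta'$ with $u_0\mid\phi(0)$ divides $\theta'$, then $\ord_\varpi\theta\ge\ord_\varpi\delta$.
\end{prop}

\begin{proof}
Take $\varpi$ to be a prime element of $A$. Choose $g_1\in A$ not divisible by $\varpi$ which vanishes at all points that are not general, and which is a multiple of $b-1$ in the CM case. Any four of the elements $u_j=\Psi(\sigma^{(j)})-1$ of the maximal ideal of $A$ generate an ideal of height $\ge3$. So for all but finitely many $j$, the element $u_j$ is coprime to $\varpi g$ and lies in no minimal prime over $(\varpi,pg_1)$. A minimal prime over $(\varpi,u_j)$ has height $2$, and therefore does not contain $pg_1$. Thus for such a $\sigma=\sigma^{(j)}$ there is a general point $z$ with $\varpi(z)=0$ satisfying \eqref{sigma}. Let $u_0$ be the prime factor of $u$ vanishing at $z$, and take the $\sigma_i$ from Lemma \ref{lem:form}.

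The elements $u,t_1,\dots,t_m$ are part of a regular system of parameters of $\mathcal A$. So the orders $\ord_J\le\ord_\fn$ are both additive on products. By the lemma they agree on $\delta'$, hence on each of its factors.

Let $\phi_1,\dots,\phi_d$ be the prime factors $\phi$ of $\delta'$ with $\varpi\mid\phi(0)$, listed with multiplicity. Let $\phi$ be one of them and $e=\ord_\fn\phi\ge1$. Since $\phi\in J^e$, the element $\phi(0)$ is divisible by $u^e$ near $z$. In particular $u_0\mid\phi(0)$. It is even divisible by $u^e\varpi$, so the initial form of $\phi$, a form of degree $e$ in $u,t$, does not contain $u^e$. Its part of lowest degree in $t$ is therefore a power of $u$ times a non-constant form $\Delta_\phi(t)$. The product of the $\Delta_{\phi_i}$ divides the squarefree form $\Delta$. Hence the $\phi_i$ are pairwise non-associated.

By hypothesis each $\phi_i$ divides $\theta'$, and so does their product. The new Euler factors are, up to units, $u^2$ and $(\Psi(\sigma^c)-1)^2$. These are prime to $\varpi$. Lemma \ref{lem:funct}\,(a) now gives $\ord_\varpi\theta\ge\sum_i\ord_\varpi\phi_i(0)=\ord_\varpi\delta$.
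\end{proof}

\section{Anticyclotomic families}\label{s:ac}

We call a CM field $k=K$ \emph{admissible} if $4$ divides $[K^+:\Q]$, all primes of $K^+$ which are bad or above $p$ split in $K$, and some prime ramifies in $K/K^+$. We then take $c$ in the inertia group of a ramified prime. It acts trivially on $T$, so $V$ is indeed absolutely irreducible over $K$. In this chapter $K$ is admissible.

A character of $G_K$ is called \emph{anticyclotomic} if it is trivial on the ideles of $K^+$ and on $K_v^*$ for all non-split $v$. Let $\kappa^\ac:G_K\to\Gamma^\ac\cong\Z_p^{[K^+:\Q]}$ be the maximal torsion-free pro-$p$ anticyclotomic quotient. For a prime $\fp\mid p$ of $K^+$ let $\Gamma_\fp$ be its maximal torsion-free quotient unramified outside $\fp$. Inertia at a prime above $\fp$ has open image in $\Gamma_\fp\cong\Z_p^{[K^+_\fp:\Q_p]}$. Also
\begin{equation}\label{split}
\text{a split prime $w\nmid\fp$ has non-zero Frobenius in $\Gamma_\fp$,}
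\end{equation}
because $x/x^c$ is not a root of unity if $x$ generates a power of $w$.

The commutators $g(g^c)^{-1}$ with $g\in G_K$ act trivially on $T$. With the facts just listed, this shows that $\kappa^\ac$ is regular. By \eqref{kummer} it also gives elements $g_j\in G_{\tilde K}$, for $j\geq1$, which are killed by all characters of $G_{K^+}$ and satisfy
\begin{equation}\label{gj}
\kappa^\ac(g_j)=2m_0\gamma_j,\qquad\gamma_j=(1,j,j^2,j^3,0,\dots,0).
\end{equation}

An \emph{anticyclotomic family} is an enlargement of $\kappa^\ac$ whose characters $\kappa_n$ are anticyclotomic and whose sets $Q_n$ consist of conjugate pairs of split primes.

\subsection{Toric periods}

Let $B/K^+$ be the totally definite quaternion algebra unramified at all finite places, and embed $K$ in $B$. At split places identify $B_v$ with $M_2(K^+_v)$ so that $K_v$ is the diagonal. Let $\mathfrak N$ be the least common multiple of the conductor of $E/K^+$ and the primes above $p$. Let $U\subset\hat B^*/\hat K^{+*}$ be of type $\Gamma_0(\mathfrak N)$ at the split places, and come from a maximal order containing $\cO_{K_v}$ at the others. We shrink $U$ at one split prime $v_0\nmid\mathfrak N$ so that $U_{v_0}$ is torsion-free. Put $\cX=B^*\backslash\hat B^*/\hat K^{+*}U$. Let $f:\cX\to\Z_p$ be the Jacquet--Langlands transfer of the newform, stabilized like $\Phi^\dagger$. Thus $T_vf=a_vf$ for $v\nmid\mathfrak Nv_0$ and $U_\fp f=\alpha_\fp f$ for $\fp\mid p$. Put $U_p=\prod U_\fp$ and $\alpha=\prod\alpha_\fp$.

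Let $\Sigma^+$ consist of the primes above $p$ and finitely many split primes not dividing $\mathfrak Nv_0$. Let $\Sigma$ be the set of primes of $K$ above $\Sigma^+$, and $\cG_\Sigma^-$ the maximal pro-$p$ anticyclotomic quotient of $\cG_\Sigma$. Define $x_j\in\hat B^*$ from $\Sigma^+$ as in Proposition \ref{prop:theta}. Let $\mathcal C_j$ be the quotient of $\hat K^*/K^*\hat K^{+*}$ by the stabilizer of $x_jU$. Its component at $v\in\Sigma^+$ is $1+v^{j_v}$, and the trace of $x_{j+1}U$ from $\mathcal C_{j+1}$ to $\mathcal C_j$ is $U_p(x_jU)$. So the elements $\alpha^{-j}\sum_{a\in\mathcal C_j}f(ax_j)[a]$ are compatible and define $P_\Sigma\in\Z_p[[\cG_\Sigma^-]]$ (cf.\ \cite{BD,CH}).

\begin{lemma}\label{lem:wald}
There are a constant $C\ne0$ independent of $\Sigma$ and an element $g_\Sigma\in\cG_\Sigma^-$ such that
$\psi(P_\Sigma)\,\psi^{-1}(P_\Sigma)=C\,\psi(g_\Sigma)\,\psi(\Theta_\Sigma)$
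for all characters $\psi$ of $\cG_\Sigma^-$ of finite order.
\end{lemma}

\begin{proof}
By Waldspurger's formula \cite{Wa}, the product of the toric integrals of $f(\,\cdot\,x_j)$ against $\psi$ and $\psi^{-1}$ is a constant times $L(E/K,\psi,1)$ times a product of normalized local integrals of matrix coefficients. At a non-split place $\psi_v=1$ and the vector is fixed, so the local term is a constant. It is non-zero by \cite{GP}. At a split place $v=ww^c$ the local integral is, in the Kirillov model, $\psi_w(-1)$ times the product of the Hecke integrals against $\psi_w$ and $\psi_w^{-1}=\psi_{w^c}$. For $v\notin\Sigma^+$ these are the $L$-factors. Passing from the toric integrals to the sums over $\mathcal C_j$ multiplies each of them by a constant times $\prod_{v\in\Sigma^+}[\cO_v^*:1+v^{j_v}]$. Thus $v\in\Sigma^+$ contributes $\psi_w(-1)Z_w(\psi_w)Z_{w^c}(\psi_{w^c})$. Now compare with \eqref{hecke}.
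\end{proof}

\begin{lemma}\label{lem:CV}
Let $\kappa$ be an anticyclotomic family. Let $\chi$ be a character of $G_{K^+}$ as in section \ref{ss:L} with $\chi^2=1$, unramified at the primes which ramify in $K$. Then $\theta(\chi\kappa)\neq0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:funct}\,(a) we may assume $\kappa=\kappa^\ac$. Let $\eta$ be the character of $K/K^+$ and $\pi=\pi_{K^+}\otimes\chi$, and fix $\fp\mid p$. The conductor of $\pi$ is prime to that of $\eta$, so $\pi\not\cong\pi\otimes\eta$. It has even exponent at every inert prime, and $[K^+:\Q]$ is even. This is the definite, generic case of Cornut and Vatsal. By \cite[Theorem 1.4]{CV} there are characters $\psi$ of $\Gamma_\fp$ of finite order and arbitrarily large conductor with $L(E/K,\chi\psi,1)\ne0$.

Let $\Sigma$ consist of the primes above $\fp$ and those where $\chi$ ramifies. Then the image of the $\chi$-twist of $\Theta_\Sigma$ in $\Z_p[[\Gamma_\fp]]$ is non-zero. The image of $\theta(\chi\kappa^\ac)$ is its product with the factors $e_w$ for the remaining $w\mid p$. These are non-zero by \eqref{split}.
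\end{proof}

\subsection{The bound given by CM points}\label{ss:ES}

\begin{prop}\label{prop:ES}
For an anticyclotomic family $\kappa$, the element $\delta(\kappa)$ divides a power of $\theta(\kappa)$.
\end{prop}

\begin{proof}
It suffices to show that $X^*=0$ at a general point $z$ with $\theta(z)\neq0$. Suppose that $0\neq x^*\in X^*$. After scaling, $x^*$ is a limit of classes $x_n^*\in H^1(K,T\otimes(\cO_z/p^N)(\psi_n^{-1}))$ satisfying the local conditions of $C^*$. Here $\psi_n=z\circ\Psi_n$, and $N=N(n)$ tends to infinity. By Lemma \ref{lem:wald}, both limits $\lim\psi_n^{\pm1}(P_{\Sigma_n})$ are non-zero. In this proof a \emph{constant} is a non-zero element of $\Z_p$ independent of $n$.

\emph{Step 1: an inert prime.} Let $\tau\in G_K$ be an inertia element above $p$ whose cyclotomic character $q$ satisfies $q^2\ne1$. Then $\omega_0=\tau c$ has eigenvalues $q$ and $1$ on $T$. For $h\in\bH$ and $\omega=h\omega_0$ we have
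\[
x^*(\omega^2)=x^*(h)+x^*(\omega_0h\omega_0^{-1})+x^*(\omega_0^2).
\]
The conjugate of $W^*$ by $\omega_0$ is isomorphic to $W$. Apply Lemma \ref{lem:indep} to $x^*$ and its conjugate. It shows that we can choose $h$ so that
\begin{equation}\label{notline}
x^*(\omega^2)\text{ does not lie on the $q^2$-eigenline of }\omega^2 .
\end{equation}
Choose a prime $\fl=\fl_n$ of $K^+$ with Frobenius $\omega_n$ in a sufficiently large finite extension. It is inert in $K$, and $N\fl\equiv q$, $a_\fl\equiv N\fl+1\bmod p^N$.

\emph{Step 2: a Shimura curve.} Let $\mathcal Y/K^+$ be the Shimura curve of the adjoint group of the quaternion algebra ramified at $\fl$ and at all infinite places but one. Its level is $U$ outside $\fl$ and the units of the maximal order at $\fl$. Put $\mathcal J=\mathrm{Pic}^0\mathcal Y$. We use the following standard facts; see \cite[Chapter 1]{N2} and \cite{BD,Lo}.
\begin{itemize}
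\item $\mathcal J$ has good reduction outside $\mathfrak Nv_0\fl$, where the Eichler--Shimura relation $\Fr_v^2-T_v\Fr_v+Nv=0$ holds. It is semistable above $p$.
\item By the theorem of \v Cerednik and Drinfeld, $\mathcal Y$ is a split Mumford curve over $K_\fl$. The dual graph of its regular semistable model has vertex set $\cX\times\Z/2$, and the neighbours of $(x,i)$ are $(T_\fl x,i+1)$. This is compatible with the Hecke correspondences outside $\fl$.
\item There are CM points $y(b)$, indexed by the $b\in K^*\backslash\hat B^*/\hat K^{+*}U$ with $b_\fl=1$ and compatible with these correspondences. The group $G_K$ acts on them through left multiplication by $\hat K^*$. At a fixed place above $\fl$ the point $y(b)$ reduces to the component $(b,0)$.
\item Over $K_\fl$ there is an exact sequence $0\to Y^\vee(1)\to T_p\mathcal J\to Y\to0$ with trivial action on $Y$. The $p$-part of the component group is a quotient of $Y^\vee$. The Kummer cocycle of a point of $\mathcal J(K_\fl)$ can be chosen so that its value at the generator $\tau_\fl$ of tame inertia lies in $Y^\vee$ and represents the component of the point.
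\item The component group is the group of divisors on the dual graph of degree $0$ on each connected component, modulo the image of the Laplacian.
\end{itemize}
Since $a_\fl\equiv N\fl+1$, the function $(x,i)\mapsto f(x)$ induces a map from the component group to $\Z/p^N$, hence $\bar f:Y^\vee\to\Z/p^N$. For a Frobenius element $\Fr\in G_{K_\fl}$ put $\xi=\bar f\circ(\Fr-1):T_p\mathcal J\to\Z/p^N$. On $Y^\vee$ it equals $(q^2-1)\bar f$. It factors through the quotient $\mathcal N$ of $T_p\mathcal J$ by $p^N$, the $T_v-a_v$ and the $U_\fp-\alpha_\fp$.

\emph{Step 3: a Galois equivariant map.} The following is a variant of the argument of \cite{BLR}. For $x\in\Z_p[G_{K^+}]$ write $x_T$ for its action on $T$, and let $x\mapsto\bar x$ be the anti-involution with $\bar g=\det(g_T)g^{-1}$. By the Eichler--Shimura relation and Chebotarev's theorem, $x+\bar x=\tr x_T$ on $\mathcal N$. If $x_T=0$, this gives $xy=\bar yx$ on $\mathcal N$ for all $y$. Computing $xy_1y_2$ in two ways, we get $xw=0$ for $w=y_1y_2-y_2y_1$. Also $\bar w=-w$, so $2w^2=\tr(w_T^2)$ on $\mathcal N$. As $V$ is absolutely irreducible, we can fix $w$ with $C_1=\tr(w_T^2)\ne0$, and a constant $C_2$ such that the image of $\Z_p[G_{K^+}]$ contains $C_2\End T$.

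For $\mu\in\mathcal N$ the number $C_1\xi(x\mu)$ thus depends only on $x_T$. Define $\beta(\mu)\in\End(T)/p^N$ by $\tr(y\beta(\mu))=C_1\xi(x\mu)$, where $y\in\End T$ and $x_T=C_2y$. Then
\[
\beta:T_p\mathcal J\to\mathcal N\to\End(T)/p^N\cong(T/p^N)^2
\]
is equivariant for left multiplication, and $\tr\beta=C_1C_2\xi$. For each $\fp\mid p$ fix an inertia element with cyclotomic character $q'\ne1$ and multiply $\beta$ by the constant $q'-1$. Then $\beta$ maps any submodule on which $I_\fp$ acts by the cyclotomic character into $(T^+/p^N)^2$.

\emph{Step 4: a cohomology class.} Fix a prime $v_1\nmid\mathfrak Nv_0$ which is trivial in the narrow ray class group defined by the reduced norms of $U$. Then $D=T_{v_1}-Nv_1-1$ maps divisors on $\mathcal Y$ to $\mathcal J$, and it multiplies $f$ by a constant. Apply the ordinary projector and $U_p^{-j}$ to the Kummer classes of the $Dy(x_j)$. The results are norm compatible and give a class in $H^1(K,T_p\mathcal J\otimes\Z_p[[\cG_{\Sigma_n}^-]])$. Let $y_n\in H^1(K,T\otimes(\cO_z/p^N)(\psi_n))^2$ be its image under $\beta$ and specialization.

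The class $y_n$ is unramified at all $w\nmid p\fl$ outside $Q_n$. This is clear where $\mathcal J$ has good reduction. The other such $w$ are split, so by \eqref{split} their decomposition group is infinite, and every class in Iwasawa cohomology is unramified there \cite[Appendix B.3]{Ru}.

At $w\mid p$ the tower is deeply ramified. By \cite[Proposition 4.3]{CG} and local duality, universal norms of points come from the Iwasawa cohomology of the largest submodule of $T_p\mathcal J$ on which an open subgroup of inertia acts by the cyclotomic character. By semistability the whole inertia group does so. By Step 3, $y_n$ comes locally from $T^+$.

Finally, $\fl$ splits completely in the fields of definition of the CM points over $K$. So Step 2 shows that $\tr y_n(\tau_\fl)$ is a constant times $\psi_n^{\pm1}(P_{\Sigma_n})$, the sign depending only on conventions.

\emph{Step 5: reciprocity.} Pair a column of $y_n$ with $x_n^*$. All local terms outside $\fl$ vanish: $x_n^*$ is trivial at $Q_n$, the line $T^+$ is isotropic, and unramified classes are orthogonal. So the term at $\fl$ vanishes too. By Step 4, some column $w$ of $\lim y_n(\tau_\fl)$ is non-zero. It satisfies $\omega^2w=q^2w$, as does the value of any cocycle on tame inertia, and $\langle w,x^*(\omega^2)\rangle=0$. This contradicts \eqref{notline}.
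\end{proof}

\subsection{Twists by characters of the totally real subfield}

\begin{prop}\label{prop:twist}
Let $\chi$ be a character of $G_{K^+}$ of $p$-power order $>2$, trivial at infinity. Suppose that it is unramified at the bad primes outside $p$ and at the primes which ramify in $K$, and totally ramified at some prime $\mathfrak q\nmid p$. Then $\delta(\chi\kappa)\mid\theta(\chi\kappa)$ for every anticyclotomic family $\kappa$.
\end{prop}

\begin{proof}
We use induction on the order of $\chi$, for all admissible $K$ at once. We may assume $\theta(\chi\kappa)\ne0$. If the order is an odd prime or $4$, let $K'$ be the extension of $K$ cut out by $\chi$. Otherwise let $K'$ be its subextension of degree $p$. Then $K'$ is admissible. Let $\mathcal S$ be the set of the $\eta\chi$, with $\eta$ a character of $\Gal(K'/K)$. For any anticyclotomic family $\kappa'$ over $K$ we claim that
\begin{equation}\label{prod}
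\delta(\chi\kappa')\quad\text{divides a power of}\quad\prod_{\chi'\in\mathcal S}\theta(\chi'\kappa').
\end{equation}
Indeed $(\kappa^\ac_{K'},\kappa'|_{K'})$ is an anticyclotomic family over $K'$, because $\kappa^\ac_K|_{K'}$ factors through $\kappa^\ac_{K'}$. Apply to it Proposition \ref{prop:ES} in the first case and the induction hypothesis in the second. Then use both parts of Lemma \ref{lem:funct}.

Each $\chi'\in\mathcal S$ is conjugate to $\chi$ over $\Q_p$ or has order $\le2$. So $\theta(\chi'\kappa)\ne0$, by conjugation or by Lemma \ref{lem:CV}. Hence $g=\prod\theta(\chi'\kappa)$ is non-zero, and so is $\delta(\chi\kappa)$.

Let $\varpi\mid\delta(\chi\kappa)$. Choose $S$ prime to $\mathfrak q$, and $\tau$ in the inertia group at $\mathfrak q$ such that $\zeta=\chi(\tau)$ generates the image of $\chi$. By \eqref{gj} the $\tau g_j$ form a test sequence, with $b=\zeta^2\neq1$. Take $\sigma$, $u_0$ and an attached enlargement $\kappa'$ from Proposition \ref{prop:move}. It is again an anticyclotomic family. Let $\phi$ be a prime factor of $\delta(\chi\kappa')$ with $u_0\mid\phi(0)$. By \eqref{prod} it divides some $\theta(\chi'\kappa')$. Put $\gamma=\kappa(\sigma)$. Lemma \ref{lem:funct}\,(a) gives
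\[
u_0\ \bigm|\ \theta(\chi'\kappa)\,\bigl(\chi'(\tau)[\gamma]-1\bigr)^{2m}\bigl(\chi'(\tau)[\gamma]^{-1}-1\bigr)^{2m}.
\]
Now $u_0\nmid g$ and $[\gamma]\equiv\zeta^{-1}\bmod u_0$. So $\chi'(\tau)=\zeta^{\pm1}$, that is, $\chi'=\chi^{\pm1}$.

It remains to see that $\theta(\chi^{-1}\kappa')\doteq\theta(\chi\kappa')$. Let $\xi$ be a character of $G_K$ of finite order, ramified at all primes above $p$ and unramified at the prime-to-$p$ part $\mathfrak N_0$ of the conductor of $E/K$. The root number of $L(E/K,\xi,s)$ is $\pm\xi(\mathfrak N_0)w(\xi)^2$, with a sign independent of $\xi$. So $\Lambda(\xi)=\pm\xi(\mathfrak N_0)\Lambda(\xi^{-1})$. If $\xi=\chi\psi$ with $\psi$ anticyclotomic, then $\xi^{-1}$ is conjugate under $c$ to $\chi^{-1}\psi$. The assertion now follows from \eqref{dense}. Thus $\phi\mid\theta(\chi\kappa')$, and Proposition \ref{prop:move} applies.
\end{proof}

\section{Families over totally real fields}\label{s:real}

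\subsection{Basic families}

A family over a totally real field is called \emph{basic} if it is regular, has $\kappa^\cyc$ as a component, all $v\in Q$ are generic, and there are $v_1,v_2,v_3\in Q$ such that the $\kappa(\tau_{v_i})$ are part of a basis of $\Gamma$. We write $\tau_i=\tau_{v_i}$. In an enlargement the images of the $\tau_i$ are still part of a basis.

A \emph{tame direction} is a family $\lambda$ over $F$ with $\Gamma=\Z_p$, such that the $\lambda_n$ are unramified above $p$ and every $v\in Q$ is generic with $\lambda(\tau_v)\ne0$.

\begin{lemma}\label{lem:basic}
(a) There is $\sigma_0\in G_F$ which fixes $F(\mu_{p^\infty},U_S^{1/p^\infty})$ and has no root of unity as an eigenvalue on $T$.

(b) Any finite number of tame directions are components of a basic family. Its other components can be taken to be $\kappa^\cyc$ and three tame directions $\nu_i$ with $\nu_i(\fp)\ne0$ for all $\fp\mid p$.
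\end{lemma}

\begin{proof}
Put $G'=G_{F(\mu_{p^\infty})}$. The Kummer map $b:G'\to\Hom(U_S,\Z_p(1))$ has open image. By Serre's open image theorem, or by the theory of complex multiplication, some $g\in G_F$ acts on $T$ by an integer $a>1$, and some $\sigma\in G'$ has no root of unity as an eigenvalue. Then $\sigma_0=g\sigma g^{-1}\sigma^{-a^2}$ proves (a).

For $\sigma'\in G'$ the commutator $[g,\sigma']$ acts trivially on $T$ and has Kummer image $(a^2-1)b(\sigma')$. So there is $\sigma_0'\in G'$ which acts on $T$ like $\sigma_0$ and has $b(\sigma_0')=d\sum_{\fp\mid p}\ord_\fp$ with $d\ne0$. Let $v$ be a prime with Frobenius $\sigma_0'$ in $F(E[p^n],U_S^{1/p^n})$. The character $\log_v-d\sum_{\fp\mid p}\ord_\fp$ of the ideles which are units outside $S$ kills $U_S$. It therefore defines an idele class character with values in $\Z/p^n$. Three disjoint sequences of new primes of this kind give the $\nu_i$.
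\end{proof}

\subsection{Variation of the twist}

\begin{prop}\label{prop:CM}
Let $K$ be admissible and let $\kappa^+$ be an enlargement of a basic family over $K^+$. Then $\delta_K(\kappa^+)\mid\theta_K(\kappa^+)$.
\end{prop}

\begin{proof}
Let $\Gamma^+,Q^+$ belong to $\kappa^+$. By specialization it suffices to treat the regular family $\kappa=(\kappa^+,\kappa^\ac)$ over $K$. We have $\delta(\kappa^\ac)\ne0$ by Lemma \ref{lem:CV} and Proposition \ref{prop:ES}. Two applications of Lemma \ref{lem:funct}\,(a) give $\delta(\kappa)\ne0$.

Let $\varpi\mid\delta(\kappa)$. The elements $[4m_0\kappa^+(\tau_i)]-1$ for $i=1,2$ are coprime. So for one of these $i$ the $\tau_i^{2m_0}g_j$ form a test sequence for $\varpi$. Take $\sigma$, $u_0$ and $\sigma_1,\dots,\sigma_m$ from Proposition \ref{prop:move}. We have $\kappa(\sigma)=2m_0\gamma$, where the component of $\gamma$ in $\Gamma^\ac$ is a primitive vector.

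\emph{Step 1: choice of the enlargement.} Fix $n$, and a field $M_n$ as in chapter \ref{s:aux}. For $N\ge n$ choose primes $v_{i,n,N}$ as there, with Frobenius $\sigma_{i,n}$ in the composite of $M_n$, of $K(E[p^N],U_S^{1/p^N})$ and of the field cut out by $\kappa^\ac\bmod p^N$. As $N$ varies they define an anticyclotomic family $\kappa^{(n)}$ with group $\Gamma^\ac\oplus\Z_p^m$. Twist it by the fixed character $[\kappa_n^+]$ and take the limit over $N$ as in chapter \ref{s:fam}, treating the primes above $Q_n^+$ like those of $Q$. This gives a complex $C^{(n)}$ and an element $\theta^{(n)}$ over
\[
\Z_p[\Gamma^+/p^n][[\Gamma^\ac\oplus\Z_p^m]].
\]
Choose $N(n)$ so that the $N(n)$-th complex and element agree with these limits over the finite quotient $A'_n$. The primes $v_{i,n,N(n)}$ define an enlargement $\kappa'$ attached to $(\sigma_i)$, with $C'=\lim C^{(n)}$ and $\theta'=\lim\theta^{(n)}$.

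\emph{Step 2: divisibility on slices.} Since $K$ has no real place, $C'$ lies in degrees $0,\dots,3$. It is generically exact, as $\delta'\neq0$. By Cayley's formula for the determinant of a complex, $\delta'\doteq d_1/(d_0d_2)$ for suitable non-zero minors $d_i$ of its three differentials. Let $d_i^{(n)}$ be the corresponding minors for $C^{(n)}$.

Let $\Xi$ be the set of characters $\xi$ of $\Gamma^+$ of finite order $>2$ such that $\xi(\kappa^+(\tau_1))$ generates the image of $\xi$, all $\xi(\kappa^+(\tau_v))$ with $v\in Q^+$ differ from $1$, and $\xi(d_0d_1d_2)\ne0$. Here $\xi$ is applied to the variables of $\Gamma^+$ only. The set $\Xi$ is Zariski dense: given a non-zero power series, specialize first the other variables and then $[\kappa^+(\tau_1)]$ to a root of unity of large order.

Let $\xi\in\Xi$. For almost all $n$, Proposition \ref{prop:twist} applies to $\chi_n=\xi\circ\kappa_n^+$ and $\kappa^{(n)}$. As $\chi_n$ ramifies at all primes of $Q_n^+$, we have $\xi(\theta^{(n)})=\theta(\chi_n\kappa^{(n)})$. For the same reason the local complexes at these primes are acyclic after inverting $p$, so that $\xi(C^{(n)})$ computes $\delta(\chi_n\kappa^{(n)})$. Hence
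\[
\xi\bigl(d_1^{(n)}\bigr)\ \bigm|\ \xi\bigl(d_0^{(n)}d_2^{(n)}\theta^{(n)}\bigr)\quad\text{after inverting }p .
\]
The left side converges to $\xi(d_1)\ne0$, so the power of the uniformizer which divides it is bounded. The quotients therefore have bounded denominators and converge. We conclude that $\xi(\delta')\mid\xi(\theta')$.

\emph{Step 3: from the slices to the family.} Write $\Gamma'=\Gamma^+\oplus\Gamma''$, where $\Gamma''$ has a basis containing $\gamma$ and the basis of $\Z_p^m$. The element $u_0$ is a cyclotomic polynomial in $[\gamma]$. After enlarging $\cO$ there is thus a character of $\Gamma''$ of finite order at which $u_0$ and all $t_i$ vanish. Take coordinates $y=(y_1,y_2,\dots)$ centred at it, so that $A'=\cO[[\Gamma^+]][[y]]$.

Fix $e\ge1$. The congruence $\delta'x\equiv\theta'\bmod(y)^e$ is a finite system of linear equations over $\cO[[\Gamma^+]][1/p]$. It is solvable at the points of the dense set $\Xi$, hence over the field of fractions. By Krull's theorem $\delta'$ divides $\theta'$ in the local ring of $A'$ at the prime $(y)$. If $\phi$ is a prime factor of $\delta'$ with $u_0\mid\phi(0)$, then $\phi\in(y)$. So $\phi$ and $\theta'$ have a common factor over the enlarged $\cO$, and therefore $\phi\mid\theta'$. Proposition \ref{prop:move} now gives $\ord_\varpi\theta(\kappa)\ge\ord_\varpi\delta(\kappa)$.
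\end{proof}

\subsection{Descent and integrality}

\begin{theorem}\label{thm:div}
Let $\kappa$ be an enlargement of a basic family over $F$. Then $\delta(\kappa)$ divides $\theta(\kappa)$ in $\Z_p[[\Gamma]][1/p]$. If $p$ is odd and $E[p]$ is irreducible, it does so in $\Z_p[[\Gamma]]$.
\end{theorem}

\begin{proof}
We use the theorem of Friedberg and Hoffstein \cite[Theorem A]{FH}: a cuspidal representation of $\mathrm{GL}_2$ which is not self-contragredient has quadratic twists with non-zero central value and with prescribed local components at any finite set of places.

Let $k$ be totally real. Let $\xi$ be a character of its cyclotomic $\Z_p$-extension, of finite order $>4$ and ramified at all $\fp\mid p$. Apply the theorem to $\pi_k\otimes\xi$. We obtain a quadratic extension $k'/k$, totally real or CM as we wish, with character $\eta$ such that $L(E/k,\eta\xi,1)\ne0$. We may require that the bad primes and those above $2p$ split, and that some prime $\mathfrak r\notin S$ ramifies. Three such steps, the first two totally real, lead from $F$ to an admissible field. In the first two steps basic families restrict to basic families. By Proposition \ref{prop:CM} it suffices to show the following. If $\delta_{k'}(\kappa)\mid\theta_{k'}(\kappa)$ for all enlargements $\kappa$ of basic families over $k$, then $\delta_k(\kappa)\mid\theta_k(\kappa)$ for all of them.

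We have $\theta_k(\eta\kappa^\cyc)\ne0$, so $g=\theta_k(\eta\kappa)\neq0$ by Lemma \ref{lem:funct}\,(a). We may assume $\theta_k(\kappa)\ne0$; then $\delta_k(\kappa)\ne0$ by Lemma \ref{lem:funct}\,(b). Let $\tau$ be an inertia element at $\mathfrak r$ with $\eta(\tau)=-1$. The $\tau\tau_1^j\tau_2^{j^2}\tau_3^{j^3}$ form a test sequence for any prime factor $\varpi$ of $\delta_k(\kappa)$. Take $\sigma,u_0,\kappa'$ from Proposition \ref{prop:move}, with $k'\subseteq M_n$. Then $\kappa'$ is an enlargement of the same basic family. Let $\phi$ be a prime factor of $\delta_k(\kappa')$ with $u_0\mid\phi(0)$. By the hypothesis and Lemma \ref{lem:funct}\,(b) it divides $\theta_k(\kappa')\theta_k(\eta\kappa')$. But
\[
\theta_k(\eta\kappa')(0)\doteq g\cdot\bigl([\kappa(\sigma)]+1\bigr)^{2m}
\]
is not divisible by $u_0$. So $\phi\mid\theta_k(\kappa')$, and the first assertion follows.

Now assume (I). It suffices to find an enlargement $\kappa'$ of $\kappa$, and of the basic family, with $p\nmid\delta(\kappa')$. For then $\delta(\kappa')\mid\theta(\kappa')$ in $A'$ by the first assertion, and we can set $t=0$ and cancel the Euler factors.

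Consider points $z=(1+y)^\beta$ with values in $\mathbb F_p((y))$, where $\beta:\Gamma\to\Z_p$ is onto. Such a point is general as soon as $\beta$ does not vanish on a certain finite set of non-zero vectors. One may take a non-zero element of each $\kappa(I_\fp)$, the $\kappa(\tau_v)$ for $v\in Q$, and the $\kappa(\Fr_w)$ for the bad $w\nmid p$. Choose $\sigma=\tau_1\tau_2^j$ so that the primitive vector $\kappa(\sigma)$ is proportional to none of these. Then there is a general $z$ with $\beta(\kappa(\sigma))=0$. If $\delta(z)\ne0$, take $\kappa'=\kappa$. Otherwise take $\kappa'$ from Lemma \ref{lem:form}. The elements $p,u,t_1,\dots,t_m$ are part of a regular system of parameters of $\mathcal A$, and the initial form of $\delta'$ is a non-zero form in $u,t$. Hence $p\nmid\delta'$.
\end{proof}

\section{Exceptional zeros in arbitrary rank}\label{s:main}

\subsection{Heights and regulators}\label{ss:heights}

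Let $\kappa$ be a family over $F$ all of whose primes $v\in Q$ are generic. At the trivial point the local complexes at $Q$ are acyclic. So the fibre of $C(\kappa)$ is Nekov\'a\v r's self-dual Selmer complex of $V$. Its cohomology is the extended Selmer group $\tilde H$ in degree $1$ and the dual of $\tilde H$ in degree $2$. There is an exact sequence \cite[\S9.6]{N1}
\[
0\to\bigoplus_{\fp\in S_1}H^0(F_\fp,V^-)\to\tilde H\to H^1_f(F,V)\to0,
\]
so $\dim\tilde H=r+\rho$. For $\fp\in S_1$ the Tate parametrization gives $V^+=\Q_p(1)$ and $V^-=\Q_p$. Each $x\in\tilde H$ has a local component $x_\fp^+\in H^1(F_\fp,V^+)=F_\fp^*\hat\otimes\Q_p$. The line $H^0(F_\fp,V^-)$ has a basis $\tilde q_\fp$ with local component $q_\fp$ at $\fp$ and $0$ elsewhere. We identify $H_f^1(F,V)$ with the space of $x\in\tilde H$ such that $\ord_\fp(x_\fp^+)=0$ for all $\fp\in S_1$. Fix a basis $x_1,\dots,x_\rho$ of it which comes from a $\Z_p$-basis of $\varprojlim\mathrm{Sel}_{p^n}(E/F)$ modulo torsion.

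For $\beta\in\Hom(\Gamma,\Q_p)$ let $h_\beta$ be the height pairing on $\tilde H$ in the sense of \cite[Chapter 11]{N1}. It is the Bockstein map of the deformation $\exp(s\beta)$, that is, the derivative at $s=0$ of the differential of the minimal model over $\Q_p[[s]]$. It is linear in $\beta$, and does not change when components or generic primes are added to the family. We normalize its sign so that
\begin{equation}\label{hq}
h_\beta(\tilde q_\fp,x)=\beta_\fp(x_\fp^+),
\end{equation}
where $\beta_\fp$ is the component of $\beta\circ\kappa$ at $\fp$. This formula holds because the Bockstein map commutes with the connecting map from the cohomology of $V^-$, sends $1\in H^0(F_\fp,V^-)$ to $\pm\beta_\fp$, and the transpose of the connecting map is $x\mapsto x_\fp^+$. For a tame direction $\lambda$ we write $h_\lambda$ for the pairing with $\beta$ the inclusion $\Z_p\subset\Q_p$. Put
\[
\cR_p(E)=\frac{\det\bigl(h_\ell\text{ in the basis }\tilde q_\fp,x_a\bigr)}{\prod_{\fp\in S_1}\ord_\fp(q_\fp)},\qquad\cR_\lambda(E)=\det\bigl(h_\lambda(x_a,x_b)\bigr)_{a,b}.
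\]
By \eqref{hq} we have $\cR_p(E)=\prod_{\fp\in S_1}\cL_\fp(E)$ if $\rho=0$. If no $\cL_\fp(E)$ vanishes, then $\cR_p(E)$ is this product times the discriminant of $h_\ell$ on the orthogonal complement of the $\tilde q_\fp$.

\begin{lemma}\label{lem:nondeg}
There is a tame direction $\lambda$ with $\sharp Q=1$ and $\cR_\lambda(E)\ne0$.
\end{lemma}

\begin{proof}
Let $\sigma\in G_{\tilde F}\sigma_0$, with $\sigma_0$ as in Lemma \ref{lem:basic}. Let $v_n$ be primes whose Frobenius elements converge to $\sigma$ in $G_{F,S}$ fast enough, and put $\lambda_n=\nu_{v_n}$. This is a tame direction.

Let $x,y$ be among the $x_a$, viewed as cocycles. Their cup product in $H^2(G_{F,S},\Q_p(1))$ is locally trivial, hence zero. Write $x\cup y=d\epsilon$, and put $w=(\sigma-1)^{-1}x(\sigma)$. The height $h_\lambda(x,y)$ is, up to sign, the limit of the invariants of $\lambda_n\cup x\cup y$ in $H^3$ with compact supports. This cocycle is the coboundary of $-\lambda_n\cup\epsilon$. The cochain $\lambda_n$ vanishes on the decomposition groups at $S$, and at $v_n$ the class $x$ is trivialized by $w$ to a precision which grows with $n$. Hence
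\[
h_\lambda(x,y)=\pm\lim\mathrm{inv}_{v_n}\bigl(\lambda_n\cup(\epsilon-w\cup y)\bigr)=\pm\bigl(\epsilon(\sigma)-\langle w,y(\sigma)\rangle\bigr).
\]
Replace $\sigma$ by $[h_1,h_2]\sigma$ with $h_1,h_2\in G_{\tilde F}$. This does not change $w$ or $y(\sigma)$, and it adds to $\epsilon(\sigma)$ the number
\[
\langle x(h_2),y(h_1)\rangle-\langle x(h_1),y(h_2)\rangle .
\]
We have $H^1(\tilde F/F,V)=0$, since the image of $G_F$ in $\mathrm{GL}(V)$ contains a scalar $\ne1$ and $\Hom_{G_F}(\Q_p(1),V)=0$. As in Lemma \ref{lem:indep}, it follows that $h\mapsto(x_a(h))_a$ maps $G_{\tilde F}$ onto a lattice in $V^\rho$. For each $a$ choose $h_1,h_2$ killed by the $x_b$ with $b\ne a$ and such that $\langle x_a(h_1),x_a(h_2)\rangle\ne0$. Let $h$ be the product of these $\rho$ commutators. Replacing $\sigma$ by $h^j\sigma$ adds $j$ times an invertible diagonal matrix to the matrix of $h_\lambda$. The sum is invertible for all but finitely many $j$.
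\end{proof}

\subsection{Main results}

For a tame direction $\lambda$ the groups $\cG_{Q_n}$ are finite. Write $\Theta_{Q_n}=\sum_g\Theta_{Q_n}(g)[g]$ and
\[
D^j(\lambda)=\lim\sum_g\Theta_{Q_n}(g)\,\lambda_n(g)^j\in\Z_p .
\]

\begin{theorem}\label{thm:main}
Let $E$ be a modular elliptic curve over a totally real field $F$, with multiplicative or good ordinary reduction at all places above the prime $p$. Let $r$ be the number of these places with split multiplicative reduction, and $\rho$ the corank of $\mathrm{Sel}_{p^\infty}(E/F)$.

(a) We have $\ord_{s=0}L_p(E,s)\ge r+\rho$. For every tame direction $\lambda$ we have $D^j(\lambda)=0$ for $j<\rho$.

(b) There is a unique $c(E)\in\Q_p$ such that for every tame direction $\lambda$
\[
D^\rho(\lambda)=\rho!\ \cR_\lambda(E)\prod_{v\in Q}(a_v-2)\cdot c(E).
\]
If $\rho=0$ then $c(E)=L(E,1)/\Omega$. In all cases
\[
L_p^{(r+\rho)}(E,0)=(r+\rho)!\ \cR_p(E)\prod_{\fp\in S_2}e_\fp(1)\cdot c(E).
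\]

(c) If $p$ is odd and $E[p]$ is irreducible, then $c(E)$ is divisible in $\Z_p$ by $\sharp(\Sha(E/F)[p^\infty]/\mathrm{div})\cdot\prod_vc_v$.
\end{theorem}

\begin{proof}
Fix a tame direction $\lambda^0$ with $\cR_{\lambda^0}(E)\ne0$, and let $\lambda$ be any tame direction. Let $\kappa=(\kappa^\cyc,\nu_1,\nu_2,\nu_3,\lambda^0,\lambda)$ be the basic family of Lemma \ref{lem:basic}, with set of primes $Q^\kappa$. Put $e_Q=\prod_{v\in Q^\kappa}(a_v-2)\neq0$. By Theorem \ref{thm:div} and the definition of $h_\beta$, there is $c_0\in\Q_p$ such that for all $\beta\in\Hom(\Gamma,\Q_p)$
\begin{equation}\label{taylor}
\theta(\kappa)\bigl(\exp(s\beta)\bigr)=c_0\det(h_\beta)\,s^{r+\rho}+O(s^{r+\rho+1}).
\end{equation}
Define
\[
c(E)=c_0\,e_Q^{-1}\prod_{\fp\in S_1}\ord_\fp(q_\fp)\prod_{\fp\in S_2}e_\fp(1)^{-1}.
\]
Take $\beta=\ell$. By Lemma \ref{lem:funct}\,(a) the left side of \eqref{taylor} is $e_QL_p(E,s)$. This proves the assertions about $L_p(E,s)$.

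Next take $\beta=\lambda+y\nu_1$ with $y\in\Q_p$. It is unramified above $p$, so \eqref{hq} gives
\[
\det h_\beta=\prod_{\fp\in S_1}\beta(\fp)\ord_\fp(q_\fp)\cdot\det\bigl(h_\beta(x_a,x_b)\bigr).
\]
Let $\theta^t$ be the limit of the images of the $\Theta_{Q^\kappa_n}$ under the tame components of $\kappa$. By Proposition \ref{prop:theta}, the left side of \eqref{taylor} is $\theta^t(\exp(s\beta))$ times the factors $e_\fp(\exp(s\beta))$ for $\fp\mid p$. For $\fp\in S_1$ this factor is $\beta(\fp)s+O(s^2)$. For all but finitely many $y$ no $\beta(\fp)$ vanishes, and then
\[
\theta^t\bigl(\exp(s\beta)\bigr)=c(E)\,e_Q\det\bigl(h_\beta(x_a,x_b)\bigr)s^\rho+O(s^{\rho+1}).
\]
The Taylor coefficients are polynomials in $y$, so this holds for $y=0$ as well. Dividing by the Euler factors at the primes which do not belong to $\lambda$, we obtain the assertions about the $D^j(\lambda)$. The same argument applies to $\lambda^0$. Hence $c(E)$ is unique and independent of $\lambda$. If $\rho=0$, then $D^0(\lambda)=\prod_{v\in Q}(a_v-2)\,L(E,1)/\Omega$ by Proposition \ref{prop:theta}. This proves (a) and (b).

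For (c) let $C_0=C(\kappa)\otimes_A\Z_p$. Then
\[
\delta(\kappa)\bigl(\exp(s\beta)\bigr)=\mathrm{vol}(C_0)\det(h_\beta)\,s^{r+\rho}+O(s^{r+\rho+1}).
\]
Here $\mathrm{vol}(C_0)\in\Q_p^*$, defined up to $\Z_p^*$, compares the determinant of $C_0$ with the chosen basis of $\tilde H$ and its dual. It is multiplicative in exact triangles, and it is the order of the torsion of $H^2$ when these are integral bases. By Theorem \ref{thm:div} we have $c_0\in\mathrm{vol}(C_0)\Z_p$.

The Selmer complex with the local conditions $E(F_v)\hat\otimes\Z_p$, placed in degree $1$, has cohomology $\varprojlim\mathrm{Sel}_{p^n}$ and the dual of $\mathrm{Sel}_{p^\infty}$. Its volume is $\sharp(\Sha[p^\infty]/\mathrm{div})$. We compare its local conditions with those of $C_0$.
\begin{itemize}
\item The primes of $Q^\kappa$ contribute $e_Q$.
\item At a bad $v\nmid p$ the unramified cohomology has index $c_v$ in $E(F_v)\hat\otimes\Z_p$, up to a unit.
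\item At a good $\fp\mid p$ the group $H^1(F_\fp,T^+)$ is the group of points of the formal group. Its index in $E(F_\fp)\hat\otimes\Z_p$ and the order of $H^2(F_\fp,T^+)$ are both $1-\alpha_\fp$ up to a unit. This contributes $e_\fp(1)$.
\item At a non-split multiplicative $\fp\mid p$ the two conditions agree, and $c_\fp e_\fp(1)$ is a unit.
\item At $\fp\in S_1$ the map $H^1(F_\fp,T^+)\to E(F_\fp)\hat\otimes\Z_p$ is onto with kernel generated by $q_\fp$, and $H^2(F_\fp,T^+)=\Z_p$. These account exactly for $\tilde q_\fp$ and its dual.
\end{itemize}
So up to a unit
\[
\mathrm{vol}(C_0)=e_Q\prod_{\fp\in S_2}e_\fp(1)\prod_{v\notin S_1}c_v\cdot\sharp\bigl(\Sha[p^\infty]/\mathrm{div}\bigr).
\]
Since $c_\fp=\ord_\fp(q_\fp)$ for $\fp\in S_1$, this proves (c).
\end{proof}

\begin{remarks}\rm
(a) If $L(E,1)\ne0$ then $D^0(\lambda)\neq0$, so $\rho=0$. Thus \eqref{old2} follows from the theorem in all cases: for $\rho>0$ both of its sides vanish.

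(b) If $\ord_{s=0}L_p(E,s)\le r+\mathrm{rank}\,E(F)$, then by (a) equality holds and $\Sha(E/F)[p^\infty]$ is finite.

(c) Specializing Theorem \ref{thm:div} to $\kappa^\cyc$ gives the analogue over $F$ of Kato's divisibility for the extended Selmer module. It holds after inverting $p$ in general, and integrally for odd $p$ and irreducible $E[p]$. The integral statements are valid for every period $\Omega$ allowed by Proposition \ref{prop:theta}. The exact formula in Theorem \ref{thm:main}\,(b) needs the tame variables; a relation between ideals of the cyclotomic Iwasawa algebra determines the Taylor coefficient at best up to a unit.

(d) To obtain the full conjecture of \cite{MTT} over $F$ one would still have to show that $\Sha(E/F)$ is finite, that $\cR_p(E)\ne0$, and that $c(E)$, computed with a basis of $E(F)$ modulo torsion and the N\'eron period, is the Birch--Swinnerton-Dyer quotient. None of this is proved here.
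\end{remarks}

\end{document}
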